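# Waring's problem with restricted digits: the exact order and a Weyl inequality of Vinogradov strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal E$ be the set of positive integers whose base-$b$ digits lie in a given proper subset of $\{0,\dots,b-1\}$. Under a mild congruence condition, we determine for all large $k$ the least number of $k$th powers of elements of $\mathcal E$ needed to represent every large integer. It is $\lfloor\lambda^k\rfloor+1$, where $\lambda$ is the upper limit of the ratios of consecutive elements of $\mathcal E$. The best previous bound was $b^{160k^2}$. We also prove the Hardy–Littlewood asymptotic formula with $O_b(k^2)$ variables. Both results rest on a Weyl inequality with exponent $\gg_b k^{-2}$, valid for every base and every set of at least two digits.

## 1. Introduction

Fix $b\ge2$ and $D\subseteq\{0,\dots,b-1\}$ with $r=|D|\ge2$. Let $\mathcal E=\{x_1<x_2<\cdots\}$ be the set of positive integers all of whose base-$b$ digits lie in $D$. Such sets are called *ellipsephic*. Put
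$$\vartheta=\frac{\log r}{\log b},\qquad g=\gcd(D-D),\qquad \lambda=\limsup_{i\to\infty}\frac{x_{i+1}}{x_i}\le b .$$
Let $R_s(N)$ count the ordered representations of $N$ as a sum of $s$ $k$th powers of elements of $\mathcal E$. Let $G_{\mathcal E}(k)$ be the least $s$ such that every large integer is a sum of at most $s$ such powers.

### Previous results

Biggs [1] studied Vinogradov's mean value over $\mathcal E$ for prime $b>k$ and Sidon-like digit sets, and proposed Waring's problem over $\mathcal E$ as a goal. For the quadratic mean value see also [5]. Under related hypotheses, Biggs and Brandes [2] obtained an asymptotic formula when one additional variable is unrestricted.

Green [8] solved the qualitative problem. When $D$ consists of two coprime digits, he proved
$$G_{\mathcal E}(k)\le b^{160k^2},$$
using a Weyl inequality with exponent $b^{-6k^2}$. In the real analogue, Cui and Ma [7] determined how many $k$th powers of elements of certain central Cantor sets are needed to fill an interval.

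For unrestricted integers, the best known Weyl exponent has order $k^{-2}$, and the asymptotic formula is known with about $k^2$ variables [3, 4, 10]. Chow and Dietmann [6] recently proved $G(k)\ll k$. Their proof uses smooth numbers, whose multiplicative structure is not available in $\mathcal E$.

### New results

Throughout, $k\ge2$, and $K=b^{C_0}$ for a sufficiently large absolute constant $C_0$. We use the following congruence condition.

**(C)** $g=1$, and there is no prime $p\mid b$ for which the numbers $d^k$, $d\in D$, are all congruent modulo $p$.

It holds for every $k$ if $0\in D$ and $\gcd D=1$.

**Theorem 1.** *Suppose that $r<b$ and $\gcd D=1$. Then for every $k\ge 2$,*
$$\lfloor\lambda^k\rfloor+1\le G_{\mathcal E}(k)\le\lambda^k+Kk^2 .$$
*If (C) holds and $k\ge k_0(b)$, then*
$$G_{\mathcal E}(k)=\lfloor\lambda^k\rfloor+1 .$$

The condition $\gcd D=1$ is necessary for finiteness. For large $k$, the digits $\{0,1\}$ in base $b\ge3$ give $G_{\mathcal E}(k)=(b-1)^k+1$. The decimal integers with no digit $7$ give $G_{\mathcal E}(k)=\lfloor(8/7)^k\rfloor+1$.

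The exponential growth comes entirely from the real place. The circle method itself needs far fewer variables.

**Theorem 2.** *Suppose that $g=1$ and $s\ge Kk^2$. Then*
$$R_s(N)=\mathfrak S_s(N)\,\mathfrak J_s(N)+o\big(N^{s\vartheta/k-1}\big),$$
*where $\mathfrak S_s$ and $\mathfrak J_s$ are the local densities defined in Section 5. The function $\mathfrak J_s$ is continuous, nonnegative and not identically zero, and $\mathfrak J_s(b^k\nu)=r^sb^{-k}\mathfrak J_s(\nu)$. Under (C), we have $\mathfrak S_s(N)\asymp1$.*

To state the main analytic result, write $X=b^n$ and $e(t)=e^{2\pi it}$, let $\mathbb E$ denote an average, and put
$$\mathcal D_n=\Big\{\sum_{0\le i<n}d_ib^i:d_i\in D\Big\},\qquad F_n(P)=\mathbb E_{x\in\mathcal D_n}e(P(x)).$$
Let $F_n^*(\alpha)$ be the supremum of $|F_n(P)|$ over real polynomials $P(x)=\alpha x^k+(\text{lower terms})$. Put
$$H_n(\alpha)=\min\Big(X,\ \min_{q\ge1}\max\big(q,X^k\|q\alpha\|\big)\Big).$$

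**Theorem 3.** *For every $b$ and $D$ as above,*
$$F_n^*(\alpha)\ll_{b,k} H_n(\alpha)^{-1/(Kk^2)},\qquad\int_0^1F_n^*(\alpha)^{s}\,d\alpha\ll_{b,k} X^{-k}\quad(s\ge Kk^2).$$

Neither estimate loses a factor $X^\varepsilon$, and the bound $X^{-k}$ is best possible. The dependence on $k$ in Theorems 2 and 3 has the same order as the best known for unrestricted integers. We have not optimized $K$, and the exact value of $G_{\mathcal E}(k)$ for small $k$ remains open.

### Method

We use neither efficient congruencing nor decoupling. We cover the set of polynomials with $|F_n(P)|$ large by boxes, and bound the number of boxes by induction on scales.

We take from Chow and Dietmann [6] the idea of counting large values on a fibre through a Gram matrix, with a step length adapted to the size of the sum. They use it for monomials over smooth numbers. We apply it to the whole space of polynomials, where translations can replace factorizations. Discarding the low-degree coefficients makes all off-diagonal Gram entries small. The Weyl estimates needed for those entries come from a first, cruder pass of the same argument.

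**Conventions.** We write $Y=b^m$, $d_-=\min D$, $d_+=\max D$ and $D'=(D-d_-)/g$. Unless indicated otherwise, implied constants and the meaning of "large" may depend on $b,k,s$ and on the fixed parameters $A,\delta$ below. They never depend on $n$, $L$ or the polynomial. We write $W(k,A)$ for the assertion that $F_n^*(\alpha)\ll H_n(\alpha)^{-1/A}$ in degree $k$.

## 2. A reduction, and the quadratic case

**Lemma 2.1.** *Let $0<\delta<1$ and $\kappa=\max(5/4,k-2)$. Suppose the following holds for all large $m$. Whenever $P(x)=\alpha x^k+(\text{lower terms})$ and $T,T'\in\mathbb N$ satisfy*
$$\big|\mathbb E_{x,y\in\mathcal D_m}e(P(T'x+Ty))\big|\ge Y^{-\delta},\tag{2.1}$$
*there is $1\le q\le Y$ with $\|qk\alpha T'T^{k-1}\|\le Y^{-\kappa}$. Then $W(k,5/\delta)$ holds.*

*Proof.* Let $\eta=|F_n(P)|>0$. Let $m$ be the least integer above a large fixed threshold with $Y^{-\delta}\le\eta$. Then $Y\ll\eta^{-1/\delta}$, so it suffices to prove $H_n(\alpha)\ll Y^5$. This is clear if $n<3m$, so assume $n\ge3m$.

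Take disjoint windows $[a,a+m)$ and $[a',a'+m)$ of digit positions in $[0,n)$. For some choice of the other digits, with total contribution $z$, the average of $e(P(z+b^{a'}x+b^ay))$ has modulus at least $\eta$. The hypothesis therefore gives a rational approximation to $k\alpha b^c$, where $c=a'+(k-1)a$.

The choice $a'=a+m$ gives values of $c$ from $m$ to $kn-(2k-1)m$, in steps of $k$. The choice $a'=a-m$ gives values from $(k-1)m$ to $kn-(k+1)m$, also in steps of $k$. These ranges overlap. So there are exponents $m=c_0<\dots<c_J=kn-(k+1)m$, with gaps at most $k$, such that
$$k\alpha b^{c_i}=\frac{p_i}{q_i}+\epsilon_i,\qquad 1\le q_i\le Y,\qquad q_i|\epsilon_i|\le Y^{-\kappa}.$$

The number $q_iq_{i+1}(\epsilon_{i+1}-b^{c_{i+1}-c_i}\epsilon_i)$ is an integer of modulus at most $(1+b^k)Y^{1-\kappa}<1$. It therefore vanishes, and
$$|\epsilon_0|=b^{c_0-c_J}|\epsilon_J|\le Y^{k+2-\kappa}X^{-k}\le Y^4X^{-k}.$$
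Thus $q=kYq_0$ satisfies $q\le kY^2$ and $\|q\alpha\|\le Y^5X^{-k}$. ∎

**Lemma 2.2.** *$W(2,A_0)$ holds with $A_0=5000b^{14}$.*

*Proof.* Put $t=10b^7$, and let $p(z)$ be the distribution of a sum of $t$ independent uniform elements of $\mathcal D_m$. We first show that
$$\sum_zp(z)^2\le Y^{-9/10}.\tag{2.2}$$

Let $d^*=\max D'$. The set $D'$ contains $0$ and generates $\mathbb Z/d^*\mathbb Z$, so some sum of $d^*$ of its elements is congruent to $1$ modulo $d^*$. Hence $1=\sum_{d\in D'}c_dd$ with integers $c_d$ satisfying $\sum|c_d|\le2b$.

If $\|\theta\|\ge1/(2b)$, it follows that $\|d\theta\|\ge1/(4b^2)$ for some $d\in D'$. The function $\phi(\theta)=|\mathbb E_{d\in D'}e(d\theta)|$ then satisfies
$$\phi(\theta)^2\le1-16r^{-2}\|d\theta\|^2\le1-b^{-6}.$$
At most one of the points $(\theta+j)/b$, $0\le j<b$, has distance less than $1/(2b)$ from $\mathbb Z$. Integrating out one factor at a time gives
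$$\sum_zp(z)^2=\int_0^1\prod_{0\le i<m}\phi(b^i\theta)^{2t}d\theta\le\Big(\sup_\theta\frac1b\sum_{0\le j<b}\phi\Big(\frac{\theta+j}b\Big)^{2t}\Big)^m\le\Big(\frac{1+be^{-10b}}b\Big)^m .$$
This proves (2.2).

Now let $S$ be the average in (2.1), with $k=2$ and $\delta=1/(10t^2)$. Its phase is $\beta xy$ plus functions of $x$ alone and of $y$ alone, where $\beta=2\alpha TT'$. Apply Hölder's inequality in $x$ and expand the $t$th power of the average over $y$. This gives
$$|S|^t\le\sum_zp(z)\,\big|\mathbb E_xc(x)e(\beta xz)\big|$$
with $|c(x)|=1$. A second application gives
$$|S|^{t^2}\le\sum_{z,z'}c_1(z)c_2(z')e(\beta zz'),\qquad |c_1|,|c_2|\le p.$$

By Dirichlet's theorem there is a reduced fraction $a/q$ with $q\le Y^{3/2}$ and $|q\beta-a|\le Y^{-3/2}$. Cauchy's inequality, (2.2) and the standard estimate for sums of minima give
$$|S|^{2t^2}\ll Y^{-9/5}\sum_{|l|\le tY}\min\big(Y,\|\beta l\|^{-1}\big)\ll Y^{-9/5}(Y/q+1)(Y+q\log q).$$
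If $q>Y$, this is $O(Y^{-3/10}\log Y)$, contradicting $|S|^{2t^2}\ge Y^{-1/5}$. So $q\le Y$, and Lemma 2.1 gives $W(2,50t^2)$. ∎

## 3. Covering the large values

In this section $k\ge3$, and all polynomials are real and of degree at most $k$. Fix $A\ge A_0$ and an integer $1\le U\le k-2$. We assume
$$W(v,Av^3)\quad\text{for }2\le v\le U+1.\tag{3.1}$$

For $1\le u\le k-2$, the *$u$-box at level $n$* centred at $\sum\alpha_j^0x^j$ is the set of polynomials $\sum\alpha_jx^j$ with
$$\|\alpha_j-\alpha_j^0\|\le X^{1/2-j}\qquad(u<j\le k).$$
The coefficients of degree at most $u$ are unrestricted. Let $\mathcal N_u(n,L)$ be the least number of these boxes needed to cover
$$\{P:|F_n(P)|\ge b^{-L}\}.$$
This number is nonincreasing in $u$, vanishes exactly when $L<0$, and is at most $X^{k^2}$.

**Proposition 3.1.** *Assume (3.1). There is an absolute constant $C$ such that, for each fixed $0<\delta<1$,*
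$$\mathcal N_{k-2}(n,\delta n)\ll X^{Ck^2\delta\left(A+U^{-1}\log(2/\delta)\right)}.$$

Let $h$ be the least integer with $r^{h/2}\ge12k$. Fixing the top $h$ digits partitions $\mathcal D_n$ into $r^h$ *blocks* $I=z+\mathcal D_{n-h}$. Write $F_I(P)=\mathbb E_{x\in I}e(P(x))$. For $R=\sum\beta_jx^j$, put
$$\Lambda_{u,n}(R)=\max_{j>u}|\beta_j|X^j .$$
The binomial theorem shows that, for $n'\le n$ and $|z|\le X$,
$$\Lambda_{u,n}\big(R(\cdot-z)\big)\le2^{k+1}b^{k(n-n')}\Lambda_{u,n'}(R).\tag{3.2}$$
We shall also use that translation by an integer preserves $\mathbb Z[x]$.

The next lemma bounds the Gram entries. Its exponent depends on $u$ and not on $k$.

**Lemma 3.2.** *Let $1\le u\le U$ and $v=u+1$. If $X^{1/2}\le\Lambda_{u,n}(R)\le X^u$, then for all but at most $3k$ blocks $I$,*
$$F_I(R)\ll X^{-1/(10Av^4)}.$$

*Proof.* We may assume that $n$ is large. Write $\Lambda=\Lambda_{u,n}(R)$ and factor
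$$X^vR^{(v)}(Xt)=c\prod_l(t-\zeta_l).$$
The largest coefficient of this polynomial has modulus $\asymp\Lambda$, so $|c|\prod_l(1+|\zeta_l|)\gg\Lambda$.

Each block lies in its own interval $X[ib^{-h},(i+1)b^{-h}]$. Discard the block if $[ib^{-h},(i+1)b^{-h}]$ has distance less than $b^{-h}$ from some $\operatorname{Re}\zeta_l$. This discards at most $3k$ blocks. For each remaining block we have $|t-\zeta_l|\gg1+|\zeta_l|$ for all $l$. Throughout its interval, therefore,
$$|R^{(v)}|\asymp\Lambda X^{-v},\qquad R^{(v+1)}\ll\Lambda X^{-v-1}.$$

Put $m=\lfloor n/(10v)\rfloor$. Let $T=b^a$ be the largest power of $b$ not exceeding $XY^{-1}(Y/\Lambda)^{1/v}$. Since $\Lambda\le X^{v-1}$, we have $a\ge0$. Since $\Lambda\ge X^{1/2}\ge Y^{5v}$, we have $TY/X\le Y^{-4}$. In particular, the window $[a,a+m)$ lies below the top $h$ digits.

In a remaining block, fix all digits outside this window, so that $x=z+Ty$ with $y\in\mathcal D_m$. By Taylor's theorem, $R(z+Ty)$ differs from a polynomial of degree $v$ in $y$ by
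$$O\big(\Lambda(TY/X)^{v+1}\big)=O(Y^{-3}).$$
The leading coefficient $\gamma$ of that polynomial satisfies $|\gamma|\asymp\Lambda(T/X)^v\asymp Y^{1-v}$.

Let $q\ge1$. If $q|\gamma|\le1/2$, then $Y^v\|q\gamma\|\gg Y$. Otherwise $q\gg Y$. So $H_m(\gamma)\gg Y$ in degree $v$. By (3.1), the average over $y$ is $O(Y^{-1/(Av^3)})$. Averaging over the fixed digits finishes the proof. ∎

**Lemma 3.3.** *Let $1\le u\le U$ and $L\ge0$. Suppose that $n$ is large and $n\ge50A(u+1)^4L$. With $n'=\lceil n(1-u/(4k))\rceil$, we have*
$$\mathcal N_u(n,L)\le b^{2k^2h}\,\mathcal N_u(n-h,L-\vartheta h/2)+O\big(b^{13kL}\,\mathcal N_u(n',L+1)\big).$$

*Proof.* Put $\eta=b^{-L}$ and $v=u+1$, and consider polynomials with $|F_n(P)|\ge\eta$. Call $P$ *broad* if $|F_I(P)|\ge\eta/2$ for at least $6k$ blocks, and *narrow* otherwise.

*Narrow polynomials.* Here $\eta\le\eta/2+6kr^{-h}\max_I|F_I(P)|$. So some block $z+\mathcal D_{n-h}$ satisfies
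$$|F_{n-h}(P(z+\cdot))|\ge\eta r^{h/2}=b^{-L+\vartheta h/2}.$$
There are $r^h$ choices of $z$ and $\mathcal N_u(n-h,L-\vartheta h/2)$ choices of a box containing $P(z+\cdot)$. By (3.2), each choice confines $P$ to at most $(2^{k+1}b^{kh})^{k-1}$ boxes at level $n$. Since $r^h(2^{k+1}b^{kh})^{k-1}\le b^{2k^2h}$, this gives the first term.

*Broad polynomials.* There are $O(1)$ choices of $6k$ distinct blocks $I_1,\dots,I_{6k}$. Fix one, and consider the polynomials with $|F_n(P)|\ge\eta$ and $|F_{I_l}(P)|\ge\eta/2$ for every $l$. Let $P_1,\dots,P_J$ be such polynomials, none lying in the $u$-box at level $n$ centred at another. It suffices to prove
$$J\ll\eta^{-13k}\mathcal N_u(n',L+1),\tag{3.3}$$
because the boxes centred at a maximal family of this kind form a cover.

For each $i$, a proportion at least $\eta/2$ of the numbers $z\in b^{n'}\mathcal D_{n-n'}$ satisfy
$$|F_{n'}(P_i(z+\cdot))|\ge\eta/2\ge b^{-L-1}.$$
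Pigeonhole first in $z$ and then in the boxes at level $n'$. We obtain one $z$ and a set of
$$J'\ge\frac{\eta J}{2\,\mathcal N_u(n',L+1)}\tag{3.4}$$
indices for which the polynomials $P_i(z+\cdot)$ lie in a single $u$-box at level $n'$.

Let $i\ne j$ be two of these indices. By (3.2), $P_i-P_j$ is congruent modulo $\mathbb Z[x]$ to a polynomial $R$ with
$$\Lambda_{u,n}(R)\le2^{k+2}X^{1/2+u/4}\le X^u.$$
Also $\Lambda_{u,n}(R)>X^{1/2}$, since $P_i$ is not in the box centred at $P_j$. So Lemma 3.2 applies to $R$.

Give $I_1\times\dots\times I_{6k}$ the uniform probability measure, and consider the unit vectors
$$\varphi_i(y_1,\dots,y_{6k})=e\Big(\sum_lP_i(y_l)\Big)$$
in its $L^2$ space. They satisfy $|\langle\varphi_i,1\rangle|\ge\tau$, where $\tau=(\eta/2)^{6k}$. For $i\neq j$, at least $3k$ of the blocks obey the bound of Lemma 3.2. Using $n\ge50Av^4L$, we get
$$|\langle\varphi_i,\varphi_j\rangle|=\prod_l|F_{I_l}(R)|\ll X^{-3k/(10Av^4)}\le\eta^{12k}X^{-3k/(50Av^4)}.$$
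Hence $|\langle\varphi_i,\varphi_j\rangle|\le\tau^2/2$ for large $n$. For suitable $c_i$ of modulus one, summing over our $J'$ indices,
$$(\tau J')^2\le\Big|\Big\langle\sum_ic_i\varphi_i,1\Big\rangle\Big|^2\le\Big\|\sum_ic_i\varphi_i\Big\|_2^2\le J'+\tfrac12(\tau J')^2 .$$
Thus $J'\le2\tau^{-2}$, and (3.4) gives (3.3). ∎

*Proof of Proposition 3.1.* Denote the initial level by $n_0$, assumed large, and put $L_0=\delta n_0$. For $n\ge1600AL_0$, let $u(n)$ be the largest integer $u\le U$ with
$$n\ge100A(u+1)^4L_0 .$$
For smaller $n$, put $u(n)=1$. Write $\mathcal N(n,L)=\mathcal N_{u(n)}(n,L)$.

The function $u(n)$ is nondecreasing. So for $n\ge1600AL_0$ and $0\le L\le2L_0$, Lemma 3.3 gives
$$\mathcal N(n,L)\le\max\Big(b^{3k^2h}\mathcal N(n-h,L-\vartheta h/2),\ O(b^{26kL_0})\,\mathcal N(n',L+1)\Big),$$
where $n'\le n(1-u(n)/(5k))$.

Start at $(n_0,L_0)$ and repeatedly follow the larger term, stopping when $n<1600AL_0$. Call the two kinds of step narrow and broad. We always have $L\ge0$, since $\mathcal N$ vanishes exactly when $L<0$.

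If $2^i\le n/(1600AL_0)<2^{i+1}$, then $u(n)\ge u_i:=\min(U,2^{i/4-1})$. At most $1+5k/u_i\le6k/u_i$ broad steps start in this range. Only $0\le i\le\log_2(1/\delta)$ can occur, so the total number of broad steps is at most
$$B=6k\big(13+U^{-1}\log_2(2/\delta)\big).$$
For large $n_0$ we have $B\le L_0$, so the condition $L\le2L_0$ persists. It also follows that there are at most $4L_0/(\vartheta h)$ narrow steps.

At the final level we use the trivial bound $b^{k^2n}$. Altogether,
$$\log_b\mathcal N(n_0,L_0)\le12k^2L_0/\vartheta+26kBL_0+1600Ak^2L_0+O(1).$$
Since $1/\vartheta\le A$ and $\mathcal N_{k-2}\le\mathcal N$, the proposition follows. ∎

## 4. Proof of Theorem 3

The following is a form of Vinogradov's shifting argument.

**Lemma 4.1.** *Let $k\ge3$ and $0<\delta\le\vartheta/4$. If $\mathcal N_{k-2}(m,2\delta m)\ll Y^{\vartheta/2}$, then $W(k,5/\delta)$ holds.*

*Proof.* Assume (2.1) with $m$ large, and put $P_x(y)=P(T'x+Ty)$. At least $\frac12Y^{\vartheta-\delta}$ values of $x\in\mathcal D_m$ satisfy $|F_m(P_x)|\ge\frac12Y^{-\delta}\ge Y^{-2\delta}$. For two distinct such values $x,x'$, the polynomials $P_x$ and $P_{x'}$ lie in the same $(k-2)$-box. Comparing their coefficients of $y^{k-1}$ gives
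$$\|(x-x')k\alpha T'T^{k-1}\|\le2Y^{3/2-k}\le Y^{-\kappa}.$$
Now apply Lemma 2.1 with $q=|x-x'|$. ∎

**First pass.** By Lemma 2.2, (3.1) holds with $U=1$ and $A=A_0$. Take $\delta=1/(A_1k^3)$. The exponent that Proposition 3.1 gives for $\mathcal N_{k-2}(m,2\delta m)$ is
$$\frac{2C(A_0+\log A_1+3\log k)}{A_1k}.$$
This is at most $\vartheta/2$ for all $k\ge3$ if $A_1\ge A_0$ is a sufficiently large absolute power of $b$. Hence $W(k,5A_1k^3)$ holds for every $k\ge2$.

**Second pass.** Now (3.1) holds with $U=k-2$ and $A=5A_1$. If $\delta\ge1/(10A_2k^2)$ with $A_2\ge A_1$, then $\log(2/\delta)/(k-2)$ is at most an absolute constant times $\log A_2$. Take $A_2$ to be a sufficiently large absolute power of $b$. Proposition 3.1 then gives
$$\mathcal N_{k-2}(n,\delta n)\ll X^{\vartheta A_2k^2\delta/4}\qquad\text{for fixed }\ \frac1{10A_2k^2}\le\delta<1.\tag{4.1}$$
Put $w=5A_2k^2$. Lemma 4.1 with $\delta=1/(A_2k^2)$, or Lemma 2.2 when $k=2$, gives
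$$F_n^*(\alpha)\ll H_n(\alpha)^{-1/w}.\tag{4.2}$$

**The mean value.** We claim that, for large $n$ and $0<\eta\le1$,
$$\operatorname{meas}\{\alpha\in[0,1]:F_n^*(\alpha)>\eta\}\ll\eta^{-4w}X^{-k}.\tag{4.3}$$
This is trivial if $\eta\le X^{-k/(4w)}$.

If $\eta\ge X^{-1/(2w)}$, then (4.2) gives $H_n(\alpha)\ll\eta^{-w}\le X^{1/2}$ on this set. So $\|q\alpha\|\ll\eta^{-w}X^{-k}$ for some $q\ll\eta^{-w}$, and the measure is $O(\eta^{-2w}X^{-k})$.

In the remaining case $k\ge3$ and $X^{1/2}\le\eta^{-w}$. Choose $\delta=2^i/(2w)$, with $i\ge0$, such that $\eta^2\le X^{-\delta}\le\eta$. Then $\delta\le k/(2w)<1$, so only finitely many values of $\delta$ occur. Each box confines the leading coefficient to an arc of length $2X^{1/2-k}$. By (4.1), the measure is
$$\ll X^{w\delta/2}X^{1/2-k}\le\eta^{-2w}X^{-k}.$$

This proves (4.3). Integrating over $\eta$ gives
$$\int_0^1F_n^*(\alpha)^{s_0}\,d\alpha\ll X^{-k},\qquad s_0=4w+1 .\tag{4.4}$$
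Theorem 3 follows from (4.2) and (4.4). ∎

## 5. The asymptotic formula

### The local measures

Let $d_0,d_1,\dots$ be independent and uniform in $D$. Let $\omega_0$ be the law of $Z=\sum_{i\ge1}d_ib^{-i}$, and put
$$\omega=\sum_{j\in\mathbb Z}\ \sum_{d\in D\setminus\{0\}}r^j\operatorname{Law}\big(b^j(d+Z)\big).$$
This measure has no atoms, is finite on bounded sets, and satisfies $\omega(bE)=r\,\omega(E)$. Its support $\mathcal C$ consists of $0$ and all possible values of $b^j(d+Z)$. Let $\rho$ be the image of $\omega$ under $x\mapsto x^k$.

Write $\widehat{\mathbb Z}=\mathbb Z_b\times\mathbb Z'$, where $\mathbb Z_b=\prod_{p\mid b}\mathbb Z_p$ and $\mathbb Z'=\prod_{p\nmid b}\mathbb Z_p$. Let $\sigma$ be the product of the law of $\sum_{i\ge0}d_ib^i\in\mathbb Z_b$ and the uniform probability measure on the coset $d_-+g\mathbb Z'$. Let $\pi$ be the image of $\sigma$ under $x\mapsto x^k$.

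Put $s_1=s_0+1$. We shall see that for $s\ge s_1$ the convolution powers $\rho^{*s}$ and $\pi^{*s}$ have continuous densities, with respect to Lebesgue measure and Haar probability measure respectively. These densities are $\mathfrak J_s$ and $\mathfrak S_s$.

### The circle method

Let $g'$ be the largest divisor of $g$ coprime to $b$, and let $\ell$ be the order of $b$ modulo $(b-1)g'$. We use two families of measures $\mu_n$:

- **(a)** mass $r^{-n}$ at each element of $\mathcal E\cap[1,X)$;
- **(b)** the uniform probability measure on $\mathcal D_n$, for $n\equiv1\pmod\ell$.

In both cases $f(\alpha)=\int e(\alpha x^k)\,d\mu_n$ satisfies
$$f(\alpha)\ll H_n(\alpha)^{-1/w},\qquad\int_0^1|f|^{s_0}\ll X^{-k}.\tag{5.1}$$
In case (b) this follows at once from (4.2) and (4.4). In case (a), split $\mathcal E\cap[1,X)$ into the sets $db^j+\mathcal D_j$ with $d\ne0$ and $j<n$. This gives $|f|\le\sum_{j<n}r^{j+1-n}F_j^*$. Now use $H_n\le b^{k(n-j)}H_j$ for the first bound and Minkowski's inequality for the second. The resulting geometric series converge because $b^{k/w}<r$.

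The image of $\mu_n$ under $x\mapsto x/X$ converges weakly to a measure $\mu$. Here $\mu=\omega|_{[0,1]}$ in case (a) and $\mu=\omega_0$ in case (b). Put $V(\beta)=\int e(\beta x^k)\,d\mu$. By (5.1) and Fatou's lemma, $V\in L^{s_0}(\mathbb R)$. So for $s\ge s_1$ the function
$$j_s(\nu)=\int_{\mathbb R}V(\beta)^se(-\beta\nu)\,d\beta$$
is a continuous density for the image of $\mu^{\otimes s}$ under the sum of $k$th powers.

In case (a), this image agrees with $\rho^{*s}$ on $(-\infty,1]$. By scaling, $\rho^{*s}$ has a continuous density $\mathfrak J_s$ on $\mathbb R$, and
$$\mathfrak J_s(b^k\nu)=r^sb^{-k}\mathfrak J_s(\nu).\tag{5.2}$$
This holds for every $g$.

For the rest of this section, assume $g=1$ in case (a). We claim that the image of $\mu_n$ under $x\mapsto(x/X,x)\in[0,1]\times\widehat{\mathbb Z}$ converges weakly to $\mu\otimes\sigma$.

In case (b), fixing the top $i$ and bottom $i$ digits determines $x/X$ to within $b^{-i}$, and determines $x$ modulo $b^i$. Also $x\equiv d_-(b^n-1)/(b-1)\equiv d_-\pmod{g'}$. If $(q,b)=1$ and $q\nmid ag$, each remaining digit contributes to the average of $e(ax/q)$ a factor of modulus at most $1-c_q$, with $c_q>0$. That average therefore tends to zero, which proves the claim in case (b). In case (a), apply the same argument to each set $db^j+\mathcal D_j$ with $n-j$ fixed. The sets with $n-j>i$ have total mass $O(r^{-i})$.

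For $\theta\in\mathbb Q/\mathbb Z$, put $S(\theta)=\int e(\theta x^k)\,d\sigma$. It follows that
$$f(\theta+\beta X^{-k})\to S(\theta)V(\beta),\tag{5.3}$$
locally uniformly in $\beta$. Let $\mathfrak M(Q)$ be the union of the arcs $\|\alpha-\theta\|\le QX^{-k}$ over all $\theta$ with denominator at most $Q$. For fixed $Q$ and large $n$ these arcs are disjoint.

As in [2], the mean value gives convergence of the singular series. Indeed, integrating $|f|^{s_0}$ over $\mathfrak M(Q)$ and using (5.1), (5.3) and $V(0)>0$, we find $\sum_\theta|S(\theta)|^{s_0}<\infty$. Hence $\pi^{*s}$ has the continuous density
$$\mathfrak S_s(N)=\sum_{\theta\in\mathbb Q/\mathbb Z}S(\theta)^se(-N\theta).$$

Outside $\mathfrak M(Q)$ we have $H_n\ge Q$ for large $n$. By (5.1), the integral of $|f|^s$ over that region is $O(Q^{-1/w}X^{-k})$. On $\mathfrak M(Q)$ we use (5.3). Letting $n\to\infty$ and then $Q\to\infty$, we obtain, for $s\ge s_1$ and uniformly in $N\in\mathbb Z$,
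$$X^k\int_0^1f(\alpha)^se(-N\alpha)\,d\alpha=\mathfrak S_s(N)\,j_s(N/X^k)+o(1).\tag{5.4}$$

In case (a), take the least $n$ with $N<X^k$. The integral equals $r^{-ns}R_s(N)$, and $r^{ns}X^{-k}\asymp N^{s\vartheta/k-1}$. So (5.2) and (5.4) give the asymptotic formula of Theorem 2.

### Positivity

We shall use the following immediate consequence of continuity, for both $\tau=\rho$ and $\tau=\pi$.

**(P)** For $s\ge s_1$, let $\Omega_s$ be the open set where the density of $\tau^{*s}$ is positive. Then $\Omega_s$ is a dense subset of the $s$-fold sumset of $\operatorname{supp}\tau$, and $\Omega_s+\operatorname{supp}\tau\subseteq\Omega_{s+1}$.

## 6. The singular series

Put $s_2=b^3+4k$ and $M=kg^2b^2$.

**Lemma 6.1.** *Suppose that $\gcd D=1$. For $s\ge s_1+s_2$, the function $\mathfrak S_s$ is positive on a coset of $M\widehat{\mathbb Z}$. If (C) holds and $s\ge s_1+s_2+M$, it is positive everywhere.*

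*Proof.* Let $\Sigma=\operatorname{supp}\pi$. By (P), the first statement follows if the $s_2$-fold sumset of $\Sigma$ contains a coset of $M\widehat{\mathbb Z}$. Since $\Sigma$ is a product set, we check this factor by factor.

If $p\nmid bg$, the variable ranges over all of $\mathbb Z_p$. Every element of $\mathbb Z_p$ is a sum of $4k$ $k$th powers, by a classical result of Hardy and Littlewood (see [9, Chapter 2]).

If $p\mid g$ and $p\nmid b$, then $p\nmid d_-$. By the $p$-adic logarithm, the $k$th powers of the elements of $d_-(1+g^2\mathbb Z_p)$ fill $d_-^k+M\mathbb Z_p$.

It remains to treat $\mathbb Z_b$. For each pair $(d,d')\in D\times D'$, take $b$ variables with units digit $d$ and all other digits initially equal to $d_-$. For $j\ge2$, changing digit $j$ of such a variable $x$ from $d_-$ to $d_-+gd'$ adds $\Delta=gb^jd'$ to $x$. We have
$$(x+\Delta)^k-x^k=k\sum_{i=1}^k\binom{k-1}{i-1}x^{k-i}\frac{\Delta^i}i\equiv kgb^j\,d^{k-1}d'\pmod{kgb^{j+1}\mathbb Z_b},$$
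because $ij-j-1\ge2i-3\ge v_p(i)$ for $i\ge2$ and every prime $p$.

The integers $d^{k-1}d'$ have greatest common divisor $1$. By choosing how many variables of each type to change, we can therefore add any multiple of $kgb^j$, modulo $kgb^{j+1}$, to the sum of the $k$th powers. Doing this for $j=2,3,\dots$ and passing to the limit, we reach every element of a coset of $kgb^2\mathbb Z_b$. This proves the first statement.

Under (C), $\Sigma$ is not constant modulo any prime. So its differences generate $\mathbb Z/M\mathbb Z$, and its $M$-fold sumset meets every class modulo $M$. The second statement now follows from (P). ∎

Since $\widehat{\mathbb Z}$ is compact and $s_1+s_2+M\le Kk^2$, this completes the proof of Theorem 2.

## 7. The real density

Assume from now on that $r<b$. The closed set $\mathcal C$ has Lebesgue measure zero and is invariant under multiplication by $b$. Call the components $(\alpha,\beta)$ of $(0,\infty)\setminus\mathcal C$ its *gaps*. Up to scaling by powers of $b$, only finitely many gaps have ratio $\beta/\alpha$ above any given number greater than $1$.

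Every element of $\mathcal E$ is within distance $1$ of $\mathcal C$, and every element of $\mathcal C\cap(1,\infty)$ is within distance $1$ of $\mathcal E$. So the largest gap ratio is $\lambda$, and $\lambda>1$. Call the gaps of ratio $\lambda$ *maximal*. All other gaps have ratio at most some $\lambda_1\in(1,\lambda)$.

For $s\ge s_1$, let $\Omega_s=\{\nu:\mathfrak J_s(\nu)>0\}$. For $\nu>0$, let $c(\nu)$ be the least $s\ge s_1$ with $\nu\in\Omega_s$. Since $0\in\mathcal C$, (P) shows that the sets $\Omega_s$ increase with $s$. It also gives
$$c(\nu+\xi^k)\le c(\nu)+1\qquad(\xi\in\mathcal C).\tag{7.1}$$
Put $t_0=2s_1$, so that $t_0\le b^{O(1)}k^2$. The gap-filling argument in the next lemma is standard for sums of Cantor sets. Compare [7], which also perturbs a gap endpoint as we do in Proposition 7.2.

**Lemma 7.1.** *If $\xi\in\mathcal C\setminus\{0\}$ and $\nu>t_0\xi^k$, then $c(\nu)\le\lfloor\nu/\xi^k\rfloor+1$.*

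*Proof.* Write $\xi=b^j(d+\sum_{i\ge1}d_ib^{-i})$ with $d\ne0$, and choose $l$ with $k\le b^l<bk$. Let $\mathcal K\subseteq\mathcal C$ be the set obtained by letting the digits $d_i$ with $i>l$ vary. Its convex hull $[\xi_-,\xi_+]$ satisfies
$$1+\frac1{b^3k}\le\frac{\xi_+}{\xi_-}\le1+\frac1k .$$
Thus $\xi_+^k\ge(1+b^{-3})\xi_-^k$, and the derivative of $x^k$ varies by a factor less than $3$ on the hull.

We claim that for $t\ge3b+1$, the sums of $t$ $k$th powers of elements of $\mathcal K$ fill $[t\xi_-^k,t\xi_+^k]$. By an *interval of depth $i$* we mean the image under $x\mapsto x^k$ of the convex hull of a part of $\mathcal K$ obtained by fixing the next $i$ digits. Its length is at most $3b$ times that of any interval of depth $i$ or $i+1$. Its subintervals of depth $i+1$ contain both its endpoints.

Consider a sum of $t$ intervals, each of depth $i$ or $i+1$. Replacing one interval of depth $i$ by the union of its subintervals of depth $i+1$ leaves the sum unchanged. This is because each gap created is shorter than the total length of the other $t-1$ intervals. The claim follows by repeating this and using compactness.

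Now let $t\ge t_0$ and $y\in(\xi_-^k,\xi_+^k)$. By the claim and (P), there are points $\nu'\in\Omega_{s_1}$ arbitrarily close to $s_1y$. For such a point, $ty-\nu'$ is a sum of $t-s_1$ $k$th powers of elements of $\mathcal K$. So (P) gives
$$(t\xi_-^k,t\xi_+^k)\subseteq\Omega_t .$$
Since $t_0>b^3$, these intervals overlap for consecutive $t\ge t_0$. Hence $(t_0\xi^k,t\xi^k)\subseteq\Omega_t$, which proves the lemma. ∎

**Proposition 7.2.** *For all $\nu>0$ we have $c(\nu)\le\lambda^k+3t_0$. If $k$ is large in terms of $b$, then $c(\nu)\le\lfloor\lambda^k\rfloor+1$ for all $\nu>0$.*

*Proof.* Let $\alpha\le\beta$ be the nearest points of $\mathcal C$ below and above $(\nu/(2t_0))^{1/k}$. They coincide if this number lies in $\mathcal C$. Thus
$$2t_0\alpha^k\le\nu\le2t_0\beta^k.$$
Let $i$ be the least positive integer with $\nu-i\beta^k\le t_0\alpha^k$. Then $i\le2t_0$, and
$$\nu':=\nu-(i-1)\beta^k\in\big(t_0\alpha^k,\ t_0\alpha^k+\beta^k\big].$$
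By (7.1) and Lemma 7.1,
$$c(\nu)\le2t_0+\nu'/\alpha^k\le(\beta/\alpha)^k+3t_0 .\tag{7.2}$$
This proves the first statement.

Now let $k$ be large, with implied constants depending only on $b$. Call $\nu$ *expensive* if $c(\nu)>\lambda^k$. Since $\lambda_1^k+3t_0\le\lambda^k$, (7.2) shows that for an expensive $\nu$ the interval $(\alpha,\beta)$ is a maximal gap. It also shows that $\nu'>\beta^k-2t_0\alpha^k$. Therefore $|\nu/\beta^k-i|\le2t_0\lambda^{-k}$, and
$$\log\nu=\log i+k\log\beta+O(k^2\lambda^{-k}).$$

Right endpoints of distinct maximal gaps differ by a factor of at least $\lambda$, and $1\le i\le2t_0$. So distinct values of $\log i+k\log\beta$ differ by $\gg k^{-2}$. It follows that
$$\text{no two expensive numbers }\nu_1,\nu_2\text{ satisfy }k^{-4}\le\log(\nu_1/\nu_2)\le k^{-3}.\tag{7.3}$$

It remains to bound $c(\nu)$ when $\nu$ is expensive. If $\nu\le\beta^k$, Lemma 7.1 with $\xi=\alpha$ gives $c(\nu)\le\lfloor\lambda^k\rfloor+1$.

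Otherwise put $\nu_1=\nu-\beta^k>0$ and $\epsilon=k^{-5}\nu_1/\beta^k$, so that $\epsilon\ll k^{-3}$. In an expansion of $\beta$ with digits in $D$, change the digit whose place value lies in $[\epsilon\beta,b\epsilon\beta)$ to another element of $D$. This gives $\xi\in\mathcal C$ with
$$\epsilon\beta\le|\xi-\beta|\le b^2\epsilon\beta.$$
Since $(\beta/\lambda,\beta)$ is a gap and $\epsilon$ is small, we must have $\xi>\beta$. Hence
$$k^{-4}\le\frac{\xi^k-\beta^k}{\nu_1}\le2b^2k^{-4}.$$
So $\nu_2=\nu-\xi^k$ is positive, and $k^{-4}\le\log(\nu_1/\nu_2)\le k^{-3}$. By (7.3), one of $\nu_1,\nu_2$ is not expensive. Then (7.1) gives $c(\nu)\le\lfloor\lambda^k\rfloor+1$. ∎

## 8. Proof of Theorem 1

**The lower bound.** Put $\tau_\pm=d_\pm/(b-1)$, so that $0\le\tau_-<\tau_+\le1$. For $x\in\mathcal E$, both $x+\tau_-$ and $x+\tau_+$ lie in $\mathcal C$. Let $(\alpha,\beta)$ be a maximal gap with $\beta$ large. Its length exceeds $1$, so each $x\in\mathcal E$ satisfies $x\le\alpha-\tau_+$ or $x\ge\beta-\tau_-$.

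Let $N$ be the largest integer less than $(\beta-\tau_-)^k$. Every summand in a representation of $N$ is at most $(\alpha-\tau_+)^k$. Since $k\ge2$ and $\lambda\tau_+>\tau_-$, for large $\beta$ we have
$$N\ge(\beta-\tau_-)^k-1>(\beta-\lambda\tau_+)^k=\lambda^k(\alpha-\tau_+)^k .$$
So infinitely many integers require more than $\lambda^k$ summands.

**The exact value.** Assume (C), let $k$ be large in terms of $b$, and put $s=\lfloor\lambda^k\rfloor+1$. Then $s\ge Kk^2$. By Proposition 7.2, $\mathfrak J_s$ is positive on $(0,\infty)$. By continuity and (5.2), $\mathfrak J_s(N)\asymp N^{s\vartheta/k-1}$. Theorem 2 now gives
$$R_s(N)\asymp N^{s\vartheta/k-1}$$
for all large $N$. Together with the lower bound, this shows $G_{\mathcal E}(k)=s$.

**The general upper bound.** Assume only that $\gcd D=1$. Apply (5.4) in case (b), with $s=s_1+s_2$. The density $j_s$ is bounded below on some compact interval $I_0\subset(0,\infty)$ of positive length. By Lemma 6.1, $\mathfrak S_s$ is bounded below on some class modulo $M$. So for large $n\equiv1\pmod\ell$, all integers of that class in $b^{nk}I_0$ are sums of $s_1+s_2$ $k$th powers of elements of $\mathcal D_n\subseteq\mathcal E\cup\{0\}$.

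The numbers $d^k$, $d\in D$, generate $\mathbb Z/M\mathbb Z$, so every class is a sum of at most $M$ of them. Shrinking $I_0$ to an open interval $I$, we obtain the following statement.

**(∗)** For large $n\equiv1\pmod\ell$, every integer in $b^{nk}I$ is a sum of at most $s_1+s_2+M$ $k$th powers of elements of $\mathcal E$.

Put $t=\lfloor\lambda^k\rfloor+3t_0$. Suppose that infinitely many integers $N$ are not sums of at most $t+s_1+s_2+M$ such powers. For each, choose $n\equiv1\pmod\ell$ with $1\le N/X^k\le b^{k\ell}$. Pass to a subsequence along which $N/X^k\to\nu$.

By Proposition 7.2, $\nu$ lies in the open set $\Omega_t$. Fix $y\in I$ and a multiple $j$ of $\ell$ so large that $\nu-b^{-jk}y\in\Omega_t$. By (P),
$$\nu-b^{-jk}y=\xi_1^k+\dots+\xi_t^k\qquad\text{with }\xi_i\in\mathcal C .$$
Choose $z_i\in\mathcal E\cup\{0\}$ within distance $1$ of $X\xi_i$. Then
$$\frac{N-z_1^k-\dots-z_t^k}{b^{(n-j)k}}\to y .$$
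For large $N$ in the subsequence, (∗) therefore represents the remainder, which is a contradiction. Hence
$$G_{\mathcal E}(k)\le\lambda^k+3t_0+s_1+s_2+M\le\lambda^k+Kk^2 .$$
This completes the proof. ∎
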